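\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\newcommand{\cO}{\mathcal O}
\newcommand{\mx}{\mu_{\max}}
\newcommand{\mn}{\mu_{\min}}

\begin{document}

\title[ANICK'S CONJECTURE AND ELLIPTIC CURVES]
{ANICK'S CONJECTURE AND QUADRATIC ALGEBRAS ASSOCIATED WITH ELLIPTIC CURVES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Quadratic algebras, Hilbert series, Koszulity, elliptic curves}
\subjclass{16S37; 16P90; 14H60; 14F08}

\begin{abstract}
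We attach a quadratic algebra to $r$ points on the square of an elliptic curve
and use it to study Anick's conjecture on the Hilbert series of a generic
algebra with $n$ generators and $r$ quadratic relations. For $n\ge 4$ we prove
the conjecture, in each degree, for all but at most three values of $r$. For
large $n$ and every $r>n^2/4+1$ we prove it in all degrees but at most one.
\end{abstract}
\maketitle

\section{INTRODUCTION}

Let $V$ be a vector space of dimension $n$, let $R\subseteq V\otimes V$ be a
subspace of dimension $r$, and let $A=T(V)/\langle R\rangle$. If $A$ is Koszul,
then the Hilbert series of $A$ and of its quadratic dual satisfy
$$H(A,z)H(A^!,-z)=1.$$
Retakh, Serconek and Wilson \cite{RSW} call an algebra satisfying this identity
{\it numerically Koszul}. They showed that certain splitting algebras are not
Koszul by finding a coefficient of the wrong sign or a wrong Euler
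characteristic, and that for the splitting algebras of surfaces the numerical
obstruction is the only one. Their work was continued in \cite{CPS, KS}.

For a generic quadratic algebra, the question whether the numerical obstruction
is the only one goes back to Anick. Write
$$(1-nz+rz^2)^{-1}=\sum_{k\ge0}d_kz^k,$$
and let $\sum g_kz^k$ be this series cut off before its first coefficient that
is not positive. By the theorem of Golod and Shafarevich \cite{GS},
$\dim A_k\ge g_k$. Anick \cite{An} conjectured that $\dim A_k=g_k$ for all $k$
when $R$ is generic.

Anick proved this for $r\le n^2/4$ and for $r\ge n^2/2$. Between these bounds,
$g_k$ is positive exactly when $r$ is less than
$$\rho_k=\frac{n^2}{4\cos^2(\pi/(k+1))}.$$
Iyudu and Shkarin proved the conjecture for $r\ge4(n^2+n)/9$ \cite{IS1} and
constructed finite-dimensional algebras for $r>(n^2+n)/4$ \cite{IS2}. They also
showed that the least number of relations needed to obtain $A_k=0$ is
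$\lceil\rho_k\rceil$ for $k=5$ \cite{IS3}, and is $(1+o(1))\rho_k$ for fixed $k$
as $n\to\infty$ \cite{IS4}. The variant in which $R$ may change from one pair of
tensor factors to the next occurs in the theory of spin chains \cite{MFG, CM}.

We obtain two results, over any infinite field. In Section 5 we show that, for
all $n\ge4$ and $k\ge2$, the conjecture holds in degree $k$ unless
$$\rho_k-5/4\le r\le\rho_k+1.$$
Thus in each degree at most three values of $r$ are left. In Section 6 we fix
$r$ instead. Put $\cos\theta=n/(2\sqrt r)$. We show that, for $n$ large in terms
of $\epsilon>0$ and for every $r>n^2/4+1$, the conjecture holds in degree $k$
unless
$$|k+1-\pi/\theta|\le n^{\epsilon-1}.$$
Thus the Hilbert series of the generic algebra is determined up to at most one
coefficient. We do not prove the whole conjecture: the cases singled out by
these inequalities remain open, and the second result does not cover
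$r=\lfloor n^2/4\rfloor+1$. Consequences for Koszulity are drawn in Section 7.

Section 2 recalls the lower bound. In Section 3 we associate an algebra with $r$
points of $E\times E$, where $E$ is an elliptic curve. Its graded components are
dual to the spaces of sections of vector bundles $F_k$ on $E$, each obtained
from the last by a fixed functor. If all the $F_k$ were semistable of the
expected slopes, the dimensions would be those predicted by Anick. In Section 4
we control the failure of semistability by means of stability conditions on the
abelian surface $E\times E$.

Algebras obtained by iterating a functor on an elliptic curve appear in
\cite{ATV, Po}, where the functor is an equivalence. The walls that we meet in
Section 4 were classified by Minamide, Yanagida and Yoshioka \cite{MYY, YY}, and
walls have been used to compute cohomology on abelian surfaces in
\cite{LR, CNY}. We give a direct proof of the part of the classification that we
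need, using a dimension count of Crawley-Boevey \cite{CB}.

\section{HILBERT SERIES OF GENERIC ALGEBRAS}

Let $K$ be an infinite field. Throughout the paper we assume that
$$n\ge4,\qquad n^2/4<r\le n^2.$$
In particular $r\ge n+1$.

Denote by $h_k=h_k(n,r)$ the least value of $\dim A_k$ over all $R$ of dimension
$r$. It is attained on a nonempty open subset of the Grassmannian. Since $K$ is
infinite, $h_k$ does not change when $K$ is extended. Anick's conjecture states
that $h_k=g_k$.

For a real number $\rho$, define $d_k(\rho)$ by
$\sum d_k(\rho)z^k=(1-nz+\rho z^2)^{-1}$, so that $d_k=d_k(r)$. If
$\rho\le n^2/4$, all these numbers are positive. If $2\sqrt\rho\cos\phi=n$ with
$0<\phi<\pi/2$, then
$$d_k(\rho)=\rho^{k/2}\,\frac{\sin(k+1)\phi}{\sin\phi}.$$
Hence, for $k\ge2$, the numbers $d_1(\rho),\dots,d_k(\rho)$ are all positive if
and only if $\rho<\rho_k$. If they are positive except that $d_k(\rho)$ may
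vanish, then $\rho\le\rho_k$. We write $\theta$ for the angle $\phi$ belonging
to $\rho=r$. Then $g_k=d_k$ if $(k+1)\theta<\pi$, and $g_k=0$ otherwise.

\begin{lem}[\cite{GS}]\label{lem:GS}
We have $h_k\ge g_k$.
\end{lem}

\begin{proof}
Define the graded module $\Omega$ by the exact sequence
\begin{equation}\label{eq:res}
0\to\Omega\to A(-2)\otimes R\to A(-1)\otimes V\to A\to K\to0.
\end{equation}
Then $H(A,z)(1-nz+rz^2)=1+H(\Omega,z)$, and so
\begin{equation}\label{eq:GS}
\dim A_k=d_k+\sum_{j\le k}d_{k-j}\dim\Omega_j.
\end{equation}
If $g_k>0$, every term on the right is nonnegative.
\end{proof}

Adding relations can only lower $\dim A_k$. To prove that $h_k=g_k$ it is
therefore enough to exhibit one algebra with at most $r$ relations and with
$\dim A_k=g_k$. From now on we may assume that $K$ is algebraically closed and
uncountable.

\section{ALGEBRAS ASSOCIATED WITH POINTS OF $E\times E$}

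Let $E$ be an elliptic curve over $K$. For a nonzero vector bundle $F$ on $E$,
let $\mx(F)$ and $\mn(F)$ be the largest and the smallest of its
Harder--Narasimhan slopes. Recall \cite{At} that there are stable bundles of
every rational slope, and that every bundle is a direct sum of semistable ones.
We will use the following facts.

\smallskip
(E1) If $H^0(F\otimes G)\ne0$, then $\mx(F)+\mx(G)\ge0$. If $y$ is rational and
$\mx(G)+y\ge0$, then $H^0(G\otimes N)\ne0$ for some stable $N$ of slope $y$.

(E2) If $H^1(F\otimes G)\ne0$, then $\mn(F)+\mn(G)\le0$. If $y$ is rational and
$\mn(G)+y\le0$, then $H^1(G\otimes N)\ne0$ for some stable $N$ of slope $y$.
\smallskip

For the second part of (E1), choose a stable subbundle $G_0\subseteq G$ of
maximal slope. Use the Riemann--Roch theorem if the inequality is strict, and
take $N=G_0^\vee$ if it is not. Statement (E2) follows from (E1) by Serre
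duality.

Let $X=E\times E$ and let $Z=\{(p_j,q_j)\mid 1\le j\le r\}\subset X$, where the
$2r$ points $p_j,q_j$ are distinct. Let $L$ be a line bundle of degree $n$ on
$E$ and put $V=H^0(L)^*$. Evaluation at $p\in E$ gives a vector $e_p\in V$,
defined up to a scalar.

\begin{definition}
Let $A(Z)$ be the quotient of $T(V)$ by the relations $e_{p_j}\otimes e_{q_j}$,
$1\le j\le r$.
\end{definition}

For a bundle $F$ on $E$ set
$$\Psi F=\ker\Bigl(H^0(F)\otimes\cO_E\longrightarrow
\bigoplus_{j=1}^rF|_{p_j}\otimes\cO_{q_j}\Bigr).$$
This is the direct image of $(F\boxtimes\cO_E)\otimes I_Z$ on the second factor
of $X$. Define $\Psi'$ in the same way, with the two factors interchanged. We
abbreviate $H^i(X,(F\boxtimes F')\otimes I_Z)$ to $H^i_Z(F,F')$. Then
\begin{equation}\label{eq:H0}
H^0(\Psi F\otimes F')=H^0_Z(F,F')=H^0(F\otimes\Psi'F').
\end{equation}
If $\mn(F)>1$, then $F$ is globally generated and $H^1(F)=0$. The map defining
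$\Psi F$ is then surjective and the higher direct image vanishes, so that
\begin{equation}\label{eq:H1}
H^1(\Psi F\otimes F')=H^1_Z(F,F'),\quad \rk\Psi F=\deg F,\quad
\deg\Psi F=-r\rk F.
\end{equation}
The same holds for $\Psi'$.

Now define
$$F_1=L,\qquad F_{k+1}=\Psi F_k\otimes L.$$
When $F_k\ne0$ we write $\xi_k=\mx(F_k)$ and $\eta_k=\mn(F_k)$. Since $F_k$ is a
subsheaf of a sum of copies of $L$, we have $\xi_k\le n$.

\begin{prop}\label{prop:model}
We have $A(Z)_k^*=H^0(F_k)$ for $k\ge1$. If $\eta_j>1$ for $j<k$ and $\eta_k>0$,
then $\dim A(Z)_k=d_k$.
\end{prop}

\begin{proof}
The space $U_k=A(Z)_k^*$ consists of the sections of $L^{\boxtimes k}$ on $E^k$
that vanish whenever two consecutive coordinates form a point of $Z$. Suppose
that $H^0(F_k)=U_k$ and that $F_k$ is a subsheaf of $U_{k-1}\otimes L$, equal to
it away from the $q_j$. This is so for $k=1$. Then
$F_k|_{p_j}=U_{k-1}\otimes L|_{p_j}$, and the evaluation $U_k\to F_k|_{p_j}$
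sets the last coordinate equal to $p_j$. Hence a section of $U_k\otimes L$ lies
in $F_{k+1}$ if and only if it vanishes when its last two coordinates form a
point of $Z$. The first assertion follows by induction.

Under the stated hypothesis, (\ref{eq:H1}) gives $\rk F_{j+1}=\deg F_j$ and
$\deg F_{j+1}=n\deg F_j-r\rk F_j$ for $j<k$. Thus $\deg F_k=d_k$, and
$H^1(F_k)=0$.
\end{proof}

The next lemma reduces the study of $\xi_k$ and $\eta_k$ to a question about
stable bundles.

\begin{lem}\label{lem:reduce}
(a) Suppose that $A(Z)_{j+1}\ne0$, and put $x=\xi_j$, $y=n-\xi_{j+1}$. Then
$x,y\in[1,n]$, and $H^0_Z(N,N')\ne0$ for some stable bundles $N,N'$ of slopes
$x,y$.

(b) Suppose that $x=\eta_j>1$. Then $\eta_{j+1}\le n-r/x$. If $y$ is rational
and $1<y\le n-\eta_{j+1}$, then $H^1_Z(N,N')\ne0$ for some stable bundles $N,N'$
of slopes $x,y$.
\end{lem}

\begin{proof}
(a) We have $y=-\mx(\Psi F_j)$. By (E1) and (\ref{eq:H0}) there is a stable $N'$
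of slope $y$ with $H^0(F_j\otimes\Psi'N')\ne0$. Then $x+\mx(\Psi'N')\ge0$, and
(E1) supplies $N$.

We know that $x\le n$. Also $y\le n$, since $H^0(F_{j+1})\ne0$. Suppose that
$x<1$. Then $H^0(N(-p))=0$ for every $p\in E$, so
$\Psi N=H^0(N)\otimes\cO_E(-\sum q_i)$. By (E1) this forces $y\ge r>n$, a
contradiction. Thus $x\ge1$, and by symmetry $y\ge1$.

(b) The bundle $F_j$ has a semistable direct summand of slope $x$. By
(\ref{eq:H1}), its image under $\Psi$ is a summand of $\Psi F_j$ of slope
$-r/x$. This proves the first assertion. The second is proved as in (a), using
(E2) and (\ref{eq:H1}).
\end{proof}

\section{IDEAL SHEAVES OF GENERAL POINTS}

If $N$ and $N'$ have slopes $x$ and $y$, the Euler characteristic of
$(N\boxtimes N')\otimes I_Z$ is $(xy-r)\rk N\rk N'$. We will show that its sign
determines the cohomology, except when $(x,y)$ is very close to one of countably
many points of the hyperbola $xy=r$.

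\begin{definition}\label{def:crit}
A pair $(x,y)$ of rational numbers in $[1,n]$ is {\em critical} if there are
positive integers $a,b,c_1,c_2$ with
$$|b-ra|=1,\qquad c_1c_2=ab,$$
such that both $xy/r$ and $c_1x/(c_2y)$ lie in the closed interval with
endpoints $b/(ra)$ and $ra/b$.
\end{definition}

Put $r^+=r^2/(r-1)$. Every critical pair satisfies
\begin{equation}\label{eq:crit}
r-1\le xy\le r^+.
\end{equation}

We say that a property holds for {\it very general} $Z$ if it holds outside a
countable union of proper closed subsets of $X^r$.

\begin{prop}\label{prop:key}
For very general $Z$ the following holds. Let $N,N'$ be any stable bundles on
$E$, of slopes $x,y\in[1,n]$. Suppose that $xy<r$ and $H^0_Z(N,N')\ne0$, or that
$xy>r$ and $H^1_Z(N,N')\ne0$. Then $(x,y)$ is critical.
\end{prop}

It matters that one $Z$ serves for all $N$ and $N'$, because the bundles $F_k$
depend on $Z$. We prepare for the proof with three lemmas.

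The Mukai vector of $G\in D^b(X)$ is
$v(G)=\ch(G)\in\mathbb Z\oplus NS(X)\oplus\mathbb Z$. The Mukai pairing
$$\langle(a,c,b),(a',c',b')\rangle=c\cdot c'-ab'-a'b$$
is even, and $\chi(G,G')=-\langle v(G),v(G')\rangle$. Serre duality reads
$\Ext^i(G,G')=\Ext^{2-i}(G',G)^*$. We write $v=v(I_Z)=(1,0,-r)$, so that
$v^2=2r$.

By \cite{Li}, the objects without negative self-extensions form an algebraic
stack $\mathcal M$, locally of finite type. Those with $\Hom(G,G)=K$ form a
$\mathbb G_m$-gerbe over an algebraic space whose tangent space at $G$ is
$\Ext^1(G,G)$.

Call $T_1,\dots,T_s\in D^b(X)$ a {\it system} if $\Ext^l(T_i,T_j)=0$ for $l<0$,
$\Hom(T_i,T_i)=K$, and $\Hom(T_i,T_j)=0$ for $i\ne j$. The iterated extensions
of the $T_j$ form an abelian category of finite length whose simple objects are
the $T_j$. Writing $t_j=v(T_j)$, we have
\begin{equation}\label{eq:ext}
\dim\Ext^1(T_i,T_j)=\langle t_i,t_j\rangle+2\delta_{ij}.
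\end{equation}

\begin{lem}\label{lem:mukai}
For any system, $t_j^2\ge0$.
\end{lem}

\begin{proof}
As $t_j^2$ is even, it is enough to show that $\Ext^1(T_j,T_j)\ne0$. Otherwise
$T_j$ is an isolated point of the moduli space, and so is fixed by the connected
group $X\times\Pic^0(X)$. Its cohomology sheaves are then invariant under
translation, hence locally free, and are unchanged by tensoring with any element
of $\Pic^0(X)$. Taking determinants, we see that they are zero, a contradiction.
\end{proof}

\begin{lem}\label{lem:count}
For very general $Z$ the following holds. If $I_Z$ is an iterated extension of
the members of a system $T_1,\dots,T_s$, each of which occurs, then
$$\sum_{j=1}^st_j^2+2s\ge v^2+2.$$
\end{lem}

\begin{proof}
The argument follows the count by top-types in \cite{CB}. Let $G$ be an iterated
extension of the $T_j$ in which each of them occurs, with $v(G)=v$. If $T_j$ is
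a quotient of $G$, the map $G\to T_j\otimes\Hom(G,T_j)^*$ is surjective. Passing
to the kernel and repeating, we obtain a filtration
$0=G_0\subset\dots\subset G_h=G$ with
$$G_i/G_{i-1}\cong T_{j_i}^{m_i},\qquad m_i=\dim\Hom(G_i,T_{j_i})>0.$$
Fix the numerical data $(t_j)$ and $(j_i,m_i)$. There are countably many
possibilities. We bound the dimension of the stack of such filtered objects.

By (\ref{eq:ext}), the systems with the given Mukai vectors are parametrized by
countably many varieties of dimension at most $\sum(t_j^2+2)$. Suppose that the
system and $G_{i-1}$ have been chosen, and put $T=T_{j_i}$. The stack of
extensions of a sum of $m_i$ copies of $T$ by $G_{i-1}$ has dimension
$$m_i\bigl(\dim\Ext^1(T,G_{i-1})-\dim\Hom(T,G_{i-1})\bigr)-m_i^2.$$
By Serre duality this equals
$$m_i\langle t_{j_i},v(G_{i-1})\rangle+m_iz_i-m_i^2,\qquad
z_i=\dim\Hom(G_{i-1},T).$$
By Lemma \ref{lem:mukai},
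$$\sum_im_i\langle t_{j_i},v(G_{i-1})\rangle
=\frac12\Bigl(v^2-\sum_im_i^2t_{j_i}^2\Bigr)
\le\frac12\Bigl(v^2-\sum_jt_j^2\Bigr).$$

If there is no $i'<i$ with $j_{i'}=j_i$, then $z_i=0$. Otherwise take the
largest such $i'$. As $T$ does not occur in $G_{i-1}/G_{i'}$, we have
$z_i\le m_{i'}$. Thus if $l_1,\dots,l_w$ are the successive multiplicities $m_i$
belonging to one $T_j$, their contribution to $\sum(m_iz_i-m_i^2)$ is at most
$$\sum_{e=2}^wl_el_{e-1}-\sum_{e=1}^wl_e^2\le-\frac12(l_1^2+l_w^2)\le-1.$$
Altogether, the stack of filtered objects has dimension at most
\begin{equation}\label{eq:dim}
\frac12v^2+\frac12\sum_jt_j^2+s.
\end{equation}
Forgetting the filtration is injective on automorphism groups, so its image in
$\mathcal M$ also has dimension at most (\ref{eq:dim}).

This image is preserved by tensoring with $\Pic^0(X)$. The sheaves
$I_Z\otimes M$, where $M\in\Pic^0(X)$, form a substack of dimension
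$2r+2-1=v^2+1$. So if (\ref{eq:dim}) is less than $v^2+1$, the $Z$ for which
$I_Z$ has the given numerical data lie in a countable union of proper closed
subsets.
\end{proof}

From now on we fix a $Z$ for which the conclusion of Lemma \ref{lem:count}
holds.

We recall the stability conditions of Bridgeland \cite{Br}. Let $\omega$ be an
ample rational class on $X$, let $\beta\in\mathbb Q$ and let $\alpha>0$. Tilting
the category of coherent sheaves at the slope of $\beta\omega$ gives the heart
$\mathcal A_\beta$ of a bounded $t$-structure. For $u=(a,c,b)$ put
$$\zeta(u)=\langle e^{(\beta+i\alpha)\omega},u\rangle,\qquad
\nu(u)=\frac{b-\beta\,\omega\cdot c+a(\beta^2-\alpha^2)\omega^2/2}
{\omega\cdot c-a\beta\omega^2}.$$
Stability in $\mathcal A_\beta$ is defined by the slope $\nu$, which equals
$-\alpha\operatorname{Re}\zeta/\operatorname{Im}\zeta$. The following facts are
in \cite{Br} and \cite[Section 6]{MS}; see \cite{MYY} for an arbitrary ground
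field.

\smallskip
(S1) There is no nonzero map from a semistable object to one of smaller slope.
A semistable object is an iterated extension of stable objects of the same
slope, and the distinct ones form a system.

(S2) For a fixed object and fixed $\beta$, the set of $\alpha$ for which it is
stable is open, and the set for which it is semistable is closed.

(S3) If $\beta<0$, then $I_Z$ lies in $\mathcal A_\beta$ and is stable for
$\alpha\gg0$.

(S4) Let $G$ be a $\mu_\omega$-stable bundle with $\ch G=\rk G\cdot e^{-\omega}$.
For all $\alpha$, the object $G$ is stable if $\beta<-1$, and $G[1]$ is stable
if $\beta>-1$.

(S5) The Mukai pairing is negative definite on the real kernel of $\zeta$.

\begin{lem}\label{lem:wall}
Suppose that $I_Z$ is semistable but not stable for some $\omega,\alpha$ and
$\beta<0$. Then there is an integral vector $u$ with
$$u^2=0,\qquad\langle u,v\rangle=1,\qquad\nu(u)=\nu(v).$$
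\end{lem}

\begin{proof}
Let $T_1,\dots,T_s$ be the distinct stable factors of $I_Z$, and let $n_j$ be
their multiplicities. Since $v=\sum n_jt_j$, Lemma \ref{lem:count} gives
\begin{equation}\label{eq:tree}
\sum_j(n_j^2-1)t_j^2+2\sum_{i<j}n_in_j\langle t_i,t_j\rangle\le2(s-1).
\end{equation}
All the terms on the left are nonnegative. If $s=1$, then $n_1\ge2$ and
$t_1^2>0$, which is impossible. So $s\ge2$.

Join $i$ and $j$ by an edge if $\Ext^1(T_i,T_j)\ne0$. The resulting graph is
connected, because $I_Z$ is indecomposable. By (\ref{eq:tree}) it is a tree, all
the $n_j$ equal $1$, and $\langle t_i,t_j\rangle=1$ on each edge.

The numbers $\zeta(t_j)$ lie on one ray. If $t_i$ and $t_j$ are linearly
independent, their real span therefore contains a vector of negative square, by
(S5). Hence $t_i^2t_j^2<\langle t_i,t_j\rangle^2$. If they are dependent, then
$t_i^2t_j^2=\langle t_i,t_j\rangle^2$. When $s=2$ we obtain $t_1^2t_2^2\le1$, so
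one of the two even numbers $t_1^2,t_2^2$ is zero. When $s\ge3$, two distinct
leaves of the tree give orthogonal vectors, which must be proportional and so of
square zero. In both cases some leaf $j$ has $t_j^2=0$. Take $u=t_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $f_1$ and $f_2$ be the classes of $\{pt\}\times E$ and $E\times\{pt\}$. Put
$\omega=xf_1+yf_2$ and $P=xy$, so that $\omega^2=2P$. The bundle
$G=(N\boxtimes N')^\vee$ has $\ch G=\rk G\cdot e^{-\omega}$.

It is $\mu_\omega$-stable. Indeed, a nonzero subsheaf of $N\boxtimes N'$ has
slope at most $x$ on a general fiber of one projection, and at most $y$ on a
general fiber of the other. If equality holds in the first case, the subsheaf is
generically of the form $N\boxtimes N''$ with $N''\subseteq N'$. Equality in the
second case then forces $\rk N''=\rk N'$.

Choose a rational $\beta$ strictly between $-1$ and $-r/P$, and set
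$$\varphi(\alpha)=\frac{r+P(\alpha^2+\beta^2)}{-\beta}.$$
This function increases to infinity, and $\varphi(0)<r+P$. A direct computation
gives
$$\nu(v(G))-\nu(v)=\frac{\varphi(\alpha)-(r+P)}{2P(1+\beta)}.$$
Suppose that $\varphi(\alpha)<r+P$. If $P<r$, then $\beta<-1$, the stable object
$G$ has larger slope than $I_Z$, and $\Hom(G,I_Z)=H^0_Z(N,N')\ne0$. If $P>r$,
then $\beta>-1$, the stable object $G[1]$ has smaller slope than $I_Z$, and
$\Hom(I_Z,G[1])=H^1_Z(N,N')^*\ne0$. In both cases $I_Z$ is not semistable.

By (S2) and (S3) there is an $\alpha$ with $\varphi(\alpha)\ge r+P$ for which
$I_Z$ is semistable but not stable. Let $u=(a,c,b)$ be given by Lemma
\ref{lem:wall}. Then $c^2=2ab$ and $ra-b=1$, and the equation $\nu(u)=\nu(v)$
simplifies to
\begin{equation}\label{eq:wall}
(\omega\cdot c)\,\varphi(\alpha)=-2P(ra+b).
\end{equation}
Changing the sign of $u$ if necessary, we may assume that $|b-ra|=1$, $a\ge0$
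and $b>0$. By the Hodge index theorem, $(c\cdot f_1)(c\cdot f_2)\ge c^2/2=ab$.
Put $c_i=|c\cdot f_i|$. Then $|\omega\cdot c|=c_1x+c_2y$, which is nonzero by
(\ref{eq:wall}), and
\begin{equation}\label{eq:ineq}
(c_1x+c_2y)(r+P)\le2P(ra+b).
\end{equation}

If $a=0$, then $b=1$ and (\ref{eq:ineq}) gives $r+xy\le2\max(x,y)$. This is
impossible, since $r>\max(x,y)$ and $xy\ge\max(x,y)$. So $a,c_1,c_2$ are
positive. The left side of (\ref{eq:ineq}) is at least $4P\sqrt{rc_1c_2}$. Hence
$$4rc_1c_2\le(ra+b)^2=4rab+1,$$
and so $c_1c_2=ab$.

Finally, put $\gamma(t)=(t^{1/2}+t^{-1/2})/2$, so that $\gamma(t)\ge1$. Dividing
(\ref{eq:ineq}) by $4P\sqrt{rab}$, we obtain
$$\gamma\Bigl(\frac{c_1x}{c_2y}\Bigr)\,\gamma\Bigl(\frac Pr\Bigr)
\le\gamma\Bigl(\frac b{ra}\Bigr).$$
Each factor on the left is at most the right side. Thus $(x,y)$ is critical.
\end{proof}

Combining the proposition with Lemma \ref{lem:reduce}, we obtain the statement
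that will be used below.

\begin{cor}\label{cor:step}
(a) If $A(Z)_{j+1}\ne0$, then $\xi_j\ge1$, and either $\xi_{j+1}\le n-r/\xi_j$
or $(\xi_j,n-\xi_{j+1})$ is critical.

(b) If $\eta_j>1$ and $y$ is a rational number with
$r/\eta_j<y\le\min(n,n-\eta_{j+1})$, then $(\eta_j,y)$ is critical.
\end{cor}

In (b) we have used that $y>r/\eta_j\ge r/n>1$.

\section{ALL BUT THREE VALUES OF $r$}

\begin{thm}\label{thm:one}
Let $n\ge4$, $k\ge2$ and $n^2/4<r\le n^2$.

(a) If $r<\rho_k-5/4$, then $h_k=d_k$.

(b) If $r>\rho_k+1$, then $h_k=0$.

In both cases $h_k=g_k$.
\end{thm}

\begin{proof}
(a) Since $r\ge5$, we have $r^+\le r+5/4<\rho_k$. The numbers
$x_j=d_j(r^+)/d_{j-1}(r^+)$, $1\le j\le k$, are therefore positive. They satisfy
$$x_1=n,\qquad x_{j+1}=n-r^+/x_j.$$
In particular $x_j>r^+/n>1$ for $j<k$.

We claim that $\eta_j\ge x_j$ for $j\le k$. This is clear for $j=1$. Suppose
that $j<k$, that $\eta_j\ge x_j$, and that $\eta_{j+1}<x_{j+1}$. Then we can
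choose a rational $y$ with
$$r^+/x_j<y\le\min(n,n-\eta_{j+1}).$$
By Corollary \ref{cor:step}(b) the pair $(\eta_j,y)$ is critical. But
$\eta_jy>r^+$, contrary to (\ref{eq:crit}). This proves the claim. Proposition
\ref{prop:model} and Lemma \ref{lem:GS} now give $h_k=d_k$.

(b) Suppose that $A(Z)_k\ne0$. Then $\xi_k\ge0$. By Corollary \ref{cor:step}(a)
and (\ref{eq:crit}),
$$\xi_j\ge1,\qquad\xi_{j+1}\le n-(r-1)/\xi_j\qquad(j<k).$$
By induction on $j\le k$, we have $d_{j-1}(r-1)>0$ and
$\xi_j\le d_j(r-1)/d_{j-1}(r-1)$. In particular $d_k(r-1)\ge0$. Hence
$r-1\le\rho_k$, a contradiction.
\end{proof}

\begin{cor}
Let $n\ge4$ and $k\ge3$. The least number of quadratic relations on $n$
generators that define an algebra with $A_k=0$ lies between
$\lceil\rho_k\rceil$ and $\lfloor\rho_k\rfloor+2$.
\end{cor}

\begin{cor}\label{cor:count}
For given $n$, Anick's conjecture holds in all degrees for all but $O(n^{2/3})$
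values of $r$.
\end{cor}

\begin{proof}
The degrees $k\le n^{2/3}$ exclude at most three values of $r$ each. For
$k>n^{2/3}$ we have
$\rho_k-n^2/4=(n^2/4)\tan^2(\pi/(k+1))=O(n^{2/3})$. The values $r\le n^2/4$ are
covered by \cite{An}.
\end{proof}

\section{ALL BUT ONE DEGREE}

When $r$ is close to $n^2/4$, many of the thresholds $\rho_k$ lie within
distance one of $r$, and Theorem \ref{thm:one} leaves many degrees undecided. To
settle these we use the arithmetic of critical pairs.

\begin{thm}\label{thm:two}
For every $\epsilon>0$ there is an $n_0$ with the following property. If
$n\ge n_0$ and $n^2/4+1<r\le n^2$, then $h_k=g_k$ for every $k$ such that
$$|k+1-\pi/\theta|>n^{\epsilon-1}.$$
In particular, for large $n$, the generic Hilbert series agrees with
$\sum g_kz^k$ in all degrees but at most one.
\end{thm}

The proof uses two lemmas. In this section $n$ is large and $r>n^2/4+1$.
Implied constants are absolute, unless a dependence on $\epsilon$ is indicated.

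Let $\tau=\sqrt r\,e^{i\theta}$, so that $\tau^2=n\tau-r$. For real $x$ put
$$Q(x)=|x-\tau|^2=x^2-nx+r,\qquad\psi(x)=\arg(x-\bar\tau)\in(0,\pi).$$
We have $Q(x)\ge(\operatorname{Im}\tau)^2=r-n^2/4>1$. Since
$\operatorname{Im}\tau=\sqrt r\sin\theta\le n\theta$, it follows that
$\theta>1/n$. The function $\psi$ is decreasing, with
$|\psi'(x)|=\operatorname{Im}\tau/Q(x)\le n\theta/Q(x)$. The identity
$n-r/x-\bar\tau=\tau(x-\bar\tau)/x$ shows that
\begin{equation}\label{eq:rot}
\psi(n-r/x)=\psi(x)+\theta\qquad(x>0).
\end{equation}
Also
$$\psi(n)=\theta,\qquad\psi(r/n)=\pi-2\theta,\qquad\psi(0)=\pi-\theta.$$
Since $\sqrt Q$ is $1$-Lipschitz and greater than $1$, we have
\begin{equation}\label{eq:lip}
|\psi(x')-\psi(x)|\le\frac{4n\theta\,|x'-x|}{Q(x)}
\qquad\text{if }|x'-x|\le1/2.
\end{equation}

For a critical pair $(x,y)$ define its {\it error} to be
$$\Delta(x,y)=|\psi(n-y)-\psi(x)-\theta|.$$

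\begin{lem}\label{lem:error}
Let $(x,y)$ be critical, let $(a,b,c_1,c_2)$ be as in Definition \ref{def:crit},
and put $m=c_1+c_2-na$.

(a) We have $m\ge1$ and $\Delta(x,y)=O(\theta/(nm))$.

(b) If $(x',y')$ is a critical pair with the same quadruple, then
$|\psi(x')-\psi(x)|=O(\theta/n)$.

(c) For each $m\le n$, the number of quadruples that occur with this value of
$m$ is $O_\epsilon(n^\epsilon)$.
\end{lem}

\begin{proof}
By (\ref{eq:crit}), $x$ and $y$ lie in $[n/4,n]$. The three numbers $b/(ra)$,
$xy/r$ and $c_1x/(c_2y)$ are all $1+O(1/(an^2))$. Using $c_1c_2=ab$, we find
that
\begin{equation}\label{eq:near}
y-\frac rx,\qquad\frac{c_2}a-x,\qquad\frac{c_1}a-y
\qquad\text{are all }O\Bigl(\frac1{an}\Bigr).
\end{equation}
Hence
\begin{equation}\label{eq:m}
m=a\Bigl(x+\frac rx-n\Bigr)+O\Bigl(\frac1n\Bigr)
=\frac{aQ(x)}x+O\Bigl(\frac1n\Bigr).
\end{equation}
As $m$ is an integer and $n$ is large, $m\ge0$.

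Because $ab=c_1c_2$, there are positive integers $s,t,s',t'$ with $a=tt'$,
$b=ss'$, $c_1=ts'$ and $c_2=st'$. In the ring $\mathbb Z[\tau]$ we then have
\begin{equation}\label{eq:factor}
(s-t\tau)(s'-t'\tau)=b-ra-m\tau=\pm1-m\tau.
\end{equation}
Each factor on the left has absolute value at least $\operatorname{Im}\tau>1$.
Therefore $m\ne0$.

Now (\ref{eq:m}) gives $aQ(x)\ge nm/8$. Moreover
$$Q(n-r/x)=rQ(x)/x^2\ge Q(x)/4.$$
By (\ref{eq:rot}), (\ref{eq:lip}) and (\ref{eq:near}),
$$\Delta(x,y)=|\psi(n-y)-\psi(n-r/x)|
=O\Bigl(\frac\theta{aQ(x)}\Bigr)=O\Bigl(\frac\theta{nm}\Bigr).$$
This proves (a). In (b) we have $x'-x=O(1/(an))$ by (\ref{eq:near}), and the
same estimate applies.

For (c), note that the quadruple is determined by $m$, the sign in
(\ref{eq:factor}), and the divisor $s-t\tau$ of $\pm1-m\tau$. In the ring of
integers of an imaginary quadratic field, an element whose norm has $\delta$
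positive divisors has at most $6\delta^2$ divisors. Here the norm is at most
$(1+n^2)^2$, so $\delta^2=O_\epsilon(n^\epsilon)$.
\end{proof}

\begin{lem}\label{lem:sum}
Let $(x_i,y_i)$ be critical pairs with $|\psi(x_i)-\psi(x_j)|\ge\theta/2$ for
$i\ne j$. Then
$$\sum_i\Delta(x_i,y_i)\le\theta n^{\epsilon-1},$$
provided that $n$ is large in terms of $\epsilon$.
\end{lem}

\begin{proof}
There are $O(1/\theta)=O(n)$ pairs. Choose a quadruple for each of them. By
Lemma \ref{lem:error}(b) these quadruples are distinct. By parts (a) and (c) of
the same lemma, the pairs with $m\le n$ contribute
$O_\epsilon(\theta n^{\epsilon/2-1}\log n)$ to the sum. The others contribute
$O(\theta/n^2)$ each, and so $O(\theta/n)$ in all.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
We may assume that $k\ge1$. Suppose first that $A(Z)_k\ne0$. By Corollary
\ref{cor:step}(a) and (\ref{eq:rot}), for $j<k$ we have
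$$\psi(\xi_{j+1})\ge\psi(\xi_j)+\theta-\Delta_j,$$
where $\Delta_j$ is either zero or the error of a critical pair with first
coordinate $\xi_j$. Each $\Delta_j$ is $O(\theta/n)$, so $\psi(\xi_j)$ increases
by at least $\theta/2$ at each step. Thus Lemma \ref{lem:sum} applies. Since
$\xi_1=n$ and $\xi_k\ge0$, we obtain
$$k\theta-\theta n^{\epsilon-1}\le\psi(\xi_k)\le\pi-\theta.$$
Consequently $h_k=0=g_k$ whenever $k+1>\pi/\theta+n^{\epsilon-1}$.

Now suppose that $k+1<\pi/\theta-n^{\epsilon-1}$. We show by induction on
$j\le k$ that
\begin{equation}\label{eq:ind}
\psi(\eta_j)\le j\theta+\Delta_1+\dots+\Delta_{j-1},
\end{equation}
where $\Delta_i$ is now either zero or the error of a critical pair with first
coordinate $\eta_i>1$. By Lemma \ref{lem:reduce}(b), $\psi(\eta_i)$ increases by
at least $\theta$ at each step. So Lemma \ref{lem:sum} bounds every such sum of
errors by $\theta n^{\epsilon-1}$.

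The case $j=1$ is clear. Assume (\ref{eq:ind}) for some $j<k$. Then
$\psi(\eta_j)<\pi-2\theta$, so $\eta_j>r/n>1$. Put $y=\min(n,n-\eta_{j+1})$. By
Corollary \ref{cor:step}(b), either $y\le r/\eta_j$ or $(\eta_j,y)$ is critical.
Let $\Delta_j$ be zero in the first case and $\Delta(\eta_j,y)$ in the second.
Then
$$\psi(n-y)\le\psi(\eta_j)+\theta+\Delta_j
\le(j+1)\theta+\theta n^{\epsilon-1}<\pi-\theta.$$
Hence $n-y>0$, which means that $n-y=\eta_{j+1}$. This proves (\ref{eq:ind}) for
$j+1$.

We have shown that $\eta_j>1$ for $j<k$ and that $\eta_k>0$. By Proposition
\ref{prop:model} and Lemma \ref{lem:GS}, $h_k=d_k=g_k$.
\end{proof}

\section{KOSZULITY OF GENERIC ALGEBRAS}

We return to the question raised in the introduction. Suppose that
$H(A^!,z)=1+nz+rz^2$ and $d_l<0$. Then the identity $H(A,z)H(A^!,-z)=1$ must
fail in some degree at most $l$, for reasons of sign alone. Our theorems show
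that a generic algebra behaves as a Koszul algebra essentially up to the first
such degree.

\begin{cor}
Let $k\ge3$. Suppose that $r<\rho_k-5/4$, or that $n$ and $r$ are as in Theorem
\ref{thm:two} and $k+1<\pi/\theta-n^{\epsilon-1}$. Then a generic algebra $A$
has the following properties:

i) $H(A^!,z)=1+nz+rz^2$ and $H(A,z)H(A^!,-z)\equiv1\pmod{z^{k+1}}$;

ii) $\Tor^A_{i,j}(K,K)=0$ whenever $i\ne j$ and $j\le k$;

iii) for $j\le k$, the subspaces
$V^{\otimes(i-1)}\otimes R\otimes V^{\otimes(j-i-1)}$, $1\le i<j$, generate a
distributive lattice in $V^{\otimes j}$.
\end{cor}

\begin{proof}
We have $\dim A_k=d_k$, and $d_0,\dots,d_k$ are positive. By (\ref{eq:GS}),
$\Omega_j=0$ for $j\le k$. Thus (\ref{eq:res}) gives a linear free resolution of
$K$ in degrees at most $k$, which proves (ii). The space
$\Omega_3=(V\otimes R)\cap(R\otimes V)$ is dual to $A^!_3$, so (i) follows.
Statements (ii) and (iii) are equivalent by Backelin's theorem
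\cite[Chapter 2, Theorem 4.1]{PP}.
\end{proof}

\begin{rem}
\rm Over $\mathbb C$, the space $A_k^*$ is the zero energy space of an open
chain of $k$ spins of dimension $n$ in which every pair of neighbors interacts
by the same projection of rank $r$. Theorems \ref{thm:one} and \ref{thm:two}
therefore give the ground state degeneracy of a generic translation-invariant
chain. For chains with independent interactions see \cite{MFG, CM}.
\end{rem}

\begin{rem}
\rm For large $n$ and $r>n^2/4+1$, a coefficient remains undetermined only if
$\pi/\theta$ is within $n^{\epsilon-1}$ of an integer $k+1$ and, at the same
time, $\rho_k-5/4\le r\le\rho_k+1$. The vectors $u$ of Lemma \ref{lem:wall} do
define walls at which every $I_Z$ is destabilized; see \cite{MYY, CNY}. We
therefore expect that algebras other than $A(Z)$ will be needed for these last
cases.
\end{rem}

\end{document}
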